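\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Gradient potential estimates]{Riesz potential estimates for the gradient in fractional $p$-Laplace equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\in(0,1)$ and $p>1$ satisfy $\sigma:=sp-p+1>0$, and let $u$ solve $(-\Delta)^s_pu=\mu$, where $\mu$ is a signed Radon measure. We prove that $|\nabla u|^{p-1}$ is bounded pointwise, up to a lower order term, by the linear Riesz potential of order $\sigma$ of $|\mu|$. This is the nonlocal counterpart of the theorem of Kuusi and Mingione, and it holds in both the degenerate and the singular case. We also estimate the oscillation of the gradient. As a consequence, $u$ is $C^1$ when $\mu$ lies in the Lorentz space $L^{N/\sigma,1}$, and fractional $p$-harmonic functions have H\"older continuous gradient also for $1<p<2$, provided $\sigma>0$.
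\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge2$, $s\in(0,1)$, $p>1$, and let $\Omega\subset\R^N$ be open. This paper is about the gradient of solutions to
\begin{equation}\tag{$P$}\label{P}
Lu=\mu\quad\text{in }\Omega,
\end{equation}
where $L=(-\Delta)^s_p$ is defined through the form
\[
\langle Lu,\phi\rangle=\int_{\R^N}\int_{\R^N}\frac{J(u(x)-u(y))(\phi(x)-\phi(y))}{|x-y|^{N+sp}}\dd x\dd y,\qquad J(\xi)=|\xi|^{p-2}\xi .
\]
The datum lies in $\mathfrak M_b(\Omega)$, the space of signed Radon measures of finite mass on $\Omega$, extended by zero. Our standing assumption is
\begin{equation}\label{sigma}
\sigma:=sp-p+1>0 .
\end{equation}
Note that $\sigma<1$. The truncated Riesz and Wolff potentials are
\[
I^R_\alpha[\mu](x)=\int_0^R\frac{|\mu|(B_r(x))}{r^{N-\alpha}}\frac{\dd r}r,\qquad
W^R_{\alpha,p}[\mu](x)=\int_0^R\Big(\frac{|\mu|(B_r(x))}{r^{N-\alpha p}}\Big)^{\frac1{p-1}}\frac{\dd r}r .
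\]

When $p=2$, condition \eqref{sigma} reads $s>\frac12$, and the fundamental solution bounds $|\nabla u|$ by the Riesz potential of order $2s-1$. Kuusi, Nowak and Sire \cite{KNS} extended this bound to linear equations with H\"older coefficients. Diening, Kim, Lee and Nowak \cite{DKLN} extended it to nonlinear equations with linear growth.

For the local equation $-\Delta_pu=\mu$, Kilpel\"ainen and Mal\'y \cite{KiM} estimated $u$ by $W_{1,p}[\mu]$. Estimates at the gradient level began with Mingione \cite{M} and with Duzaar and Mingione \cite{DM1}, who bounded $|\nabla u|$ by $W_{1/p,p}[\mu]$ for $p\ge2$. Kuusi and Mingione \cite{KM1} then found that a linear potential suffices:
\begin{equation}\label{local}
|\nabla u(x)|^{p-1}\le C\,I_1^R[\mu](x)+C\Big(R^{-N}\int_{B_R(x)}|\nabla u|\dd y\Big)^{p-1}.
\end{equation}
See \cite{DM2,DZ,NP} for $p<2$, and \cite{KM2,KM3} for the continuity of $\nabla u$.

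For the nonlocal equation with $p\ne2$, potential theory is well developed at the level of $u$. Wolff potential estimates were proved by Kuusi, Mingione and Sire \cite{KMS} and by Kim, Lee and Lee \cite{KLL}. Gkikas \cite{G} used them to solve the problems $Lu\pm g(u)=\mu$ under subcritical or capacitary conditions. His solutions are placed in fractional spaces of order less than $s$.

Much less is known about $\nabla u$. Under \eqref{sigma}, Biswas and Topp \cite{BT} proved Lipschitz regularity for bounded data. Giovagnoli, Jesus and Silvestre \cite{GJS} proved that solutions of $Lu=0$ have H\"older continuous gradient when $2\le p<2/(1-s)$. Closest to our work, Li and Zhang \cite{LZ} obtained gradient estimates in terms of Wolff potentials in the superquadratic regime.

Our aim is to prove the analogue of \eqref{local} for all $s$ and $p$ satisfying \eqref{sigma}. To state it we fix the notion of solution. Let $L^{p-1}_{sp}$ be the space of functions with $\int|u|^{p-1}(1+|y|)^{-N-sp}\dd y<\infty$.

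\begin{definition}\label{def}
(i) A function $u\in W^{s,p}_{loc}(\Omega)\cap L^{p-1}_{sp}$ is a \emph{weak solution} of \eqref{P} if $\langle Lu,\phi\rangle=\int\phi\dd\mu$ for all $\phi\in C_0^\infty(\Omega)$.

(ii) A function $u$ is a \emph{SOLA} (solution obtained as a limit of approximations) of \eqref{P} if it is the limit in $L^{p-1}_{sp}$ of weak solutions with data $\mu_n\rightharpoonup\mu$ such that $\limsup_n|\mu_n|(B)\le|\mu|(\overline B)$ for every ball $B\Subset\Omega$.
\end{definition}

Weak solutions are SOLA, and so are the solutions of \eqref{P} constructed in \cite{KMS,G}. For $p$ near $1$ they need not belong to $W^{1,1}_{loc}$. We therefore say that $u$ \emph{has gradient} $\nabla u(x)=A$ at $x$ if, for some $c\in\R$,
\[
r^{-N}\int_{B_r(x)}|u(y)-c-A\cdot(y-x)|^{p-1}\dd y=o(r^{p-1})\quad\text{as }r\to0 .
\]
The lower order term in our estimates is
\[
S(u;x,R)=\inf_{c\in\R}R^\sigma\int_{\R^N}\frac{|u(y)-c|^{p-1}}{\max\{R,|x-y|\}^{N+sp}}\dd y .
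\]

\begin{theorem}\label{main}
Assume \eqref{sigma}, let $\mu\in\mathfrak M_b(\Omega)$, and let $u$ be a SOLA of \eqref{P}. If $B_R(x)\subset\Omega$ and $I^R_\sigma[\mu](x)<\infty$, then $u$ has a gradient at $x$ and
\begin{equation}\label{mainest}
|\nabla u(x)|^{p-1}\le C\big(I^R_\sigma[\mu](x)+S(u;x,R)\big),\qquad C=C(N,s,p).
\end{equation}
In addition, if $I^1_\sigma[\mu]^{1/(p-1)}\in L^q_{loc}(\Omega)$ for some $q\ge1$, then $u\in W^{1,q}_{loc}(\Omega)$ and $\nabla u$ is its weak gradient.
\end{theorem}

The order $\sigma$ and the power $p-1$ are dictated by scaling. For $p>2$ one has $I^R_\sigma[\mu]^{1/(p-1)}\le CW^{2R}_{\sigma/p,p}[\mu]$, with no reverse inequality. Thus \eqref{mainest} is stronger than an estimate by the Wolff potential of the same scaling.

If $sp<p-1$, even bounded data do not give a bounded gradient. Indeed, for $\frac{sp}{p-1}<\gamma<1$ the function $u=\min\{|x|,1\}^\gamma$ has $Lu\in L^\infty$.

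The oscillation of the gradient is controlled in the same way.

\begin{theorem}\label{osc}
Assume \eqref{sigma} and let $u$ be a SOLA of \eqref{P}. There is $\alpha_0=\alpha_0(N,s,p)\in(0,\sigma)$ such that, if $0\le\alpha\le\alpha_0$, $B_R(x)\cup B_R(y)\subset\Omega$ and $|x-y|\le R/8$, then
\begin{multline}\label{oscest}
|J(\nabla u(x))-J(\nabla u(y))|\\ \le C|x-y|^\alpha\big(I^R_{\sigma-\alpha}[\mu](x)+I^R_{\sigma-\alpha}[\mu](y)+R^{-\alpha}S(u;x,R)\big)
\end{multline}
whenever the right-hand side is finite. Here $C=C(N,s,p)$. Furthermore:

(i) If $I^r_\sigma[\mu]\to0$ locally uniformly in $\Omega$ as $r\to0$, then $u\in C^1(\Omega)$. This is the case if $\mu\in L^{N/\sigma,1}_{loc}(\Omega)$.

(ii) If $\mu\in L^q_{loc}(\Omega)$ with $q>N/\sigma$, then $\nabla u$ is locally H\"older continuous.
\end{theorem}

To our knowledge, for $1<p<2$ statement (ii) is new even when $\mu=0$.

We next apply Theorem \ref{main} to the absorption problem of \cite{G}.

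\begin{corollary}\label{dir}
Assume \eqref{sigma} and $sp<N$. Let $\Omega$ be bounded and $\mu\in\mathfrak M_b(\Omega)$. Let $g\in C(\R)$ be nondecreasing, with $g(0)=0$ and
\[
\int_1^\infty(g(t)-g(-t))\,t^{-\frac{N(p-1)}{N-sp}-1}\dd t<\infty .
\]
Let $u$ be the solution of $Lu+g(u)=\mu$ in $\Omega$, $u=0$ outside $\Omega$, constructed in \cite[Theorem 1.2]{G}. Then, for a.e.\ $x\in\Omega$ and $R=\dist(x,\partial\Omega)$,
\[
|\nabla u(x)|^{p-1}\le C\big(I^R_\sigma[\mu-g(u)](x)+R^{\sigma-N}|\mu|(\Omega)\big).
\]
In particular, $|\nabla u|^{p-1}$ belongs locally to the Marcinkiewicz space $L_w^{N/(N-\sigma)}$.
\end{corollary}

An ingredient of the proofs is the following Liouville theorem. For $p\ge2$ it can also be deduced from \cite{GJS}, which we do not use.

\begin{theorem}\label{liou}
Assume \eqref{sigma}. A weak solution of $Lu=0$ in $\R^N$ with $|u(x)|\le C(1+|x|)$ is affine.
\end{theorem}

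We measure the distance from $u$ to an affine function in the units of the flux $J(\nabla u)$, and show that it decays with an error linear in $|\mu|$. In the local theory, the use of such quantities and the alternative between a degenerate and a nondegenerate regime go back to \cite{KM1,BCDKS}. We also use truncations as test functions \cite{BG} and improvement of flatness by compactness \cite{Sa}.

Two points are specific to the present setting. First, for $p<2$ the linearized kernel is infinite on a hyperplane, so an $L^1$ tail does not control the linearized equation. We use a stronger tail, which is propagated by a trace estimate (Lemma \ref{trace}). Second, the degenerate regime is handled by Theorem \ref{liou}. Its proof needs a strong maximum principle only at points where the solution is already known to be regular.

Our results are interior and concern the model kernel. The constants are not claimed to be stable as $s\to1$.

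\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s2} introduces the excess. In Section \ref{s3} we prove its decay near a nonconstant affine function. Section \ref{s4} contains the proof of Theorem \ref{liou}. In Section \ref{s5} we obtain decay at every scale and prove the remaining results.

\section{Weak solutions and affine approximation}\label{s2}

\subsection{Notation and known estimates}
Constants depend only on $N,s,p$ unless otherwise indicated. We write $T_k(t)=\max\{-k,\min\{t,k\}\}$. In double integrals we omit $\dd x\dd y$ and put
\[
z=x-y,\qquad\omega=z/|z|,\qquad[f]=f(x)-f(y),\qquad Df=[f]/|z| .
\]
Thus $\langle Lu,\phi\rangle=\iint J(Du)[\phi]\,|z|^{-N-\sigma}$.

By \eqref{sigma}, an affine function $\ell$ belongs to $L^{p-1}_{sp}$. It satisfies $L\ell=0$, because $J(D\ell)$ is an odd function of $z$. By mollification, a weak solution of \eqref{P} satisfies
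\begin{equation}\label{test}
|\langle Lu,\phi\rangle|\le\|\phi\|_{L^\infty}|\mu|(\Omega)
\end{equation}
for every bounded $\phi\in W^{s,p}(\R^N)$ with compact support in $\Omega$.

For $a,t\ge0$ set $\psi_a(t)=(a+t)^{p-2}t$, with $\psi_a(0)=0$. Put $p_0=\min\{1,p-1\}$ and $p_1=\max\{1,p-1\}$. For scalars or vectors $\xi,\zeta$ and for $\lambda\ge1$,
\begin{equation}\label{J}
|J(\xi+\zeta)-J(\xi)|\approx\psi_{|\xi|}(|\zeta|),\qquad\lambda^{p_0}\psi_a(t)\le\psi_a(\lambda t)\le\lambda^{p_1}\psi_a(t).
\end{equation}
In particular $\psi_a(t+t')\le C(\psi_a(t)+\psi_a(t'))$. Separating the case of small $t/a$, we also get, for every $\eps>0$,
\begin{equation}\label{young}
\psi_a(t)\le\eps a^{p-1}+C_\eps t^{p-1},\qquad t^{p-1}\le\eps a^{p-1}+C_\eps\psi_a(t).
\end{equation}

\begin{lemma}\label{rellich}
Let $(V_n)$ be bounded in $L^\infty(B_3)$, and suppose that the integrals of $[V_n]^2|z|^{-N-\sigma}$ over $(B_3\times B_3)\cap\{|\omega_1|\ge\frac12\}$ are bounded. Then a subsequence converges a.e.\ in $B_2$.
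\end{lemma}
\begin{proof}
Let $\zeta_\delta$ be a mollifier supported in $\{|z|<\delta,\ |z_1|>|z|/2\}$. By Jensen's inequality, $\|V_n-V_n*\zeta_\delta\|_{L^2(B_2)}^2\le C\delta^\sigma$. For fixed $\delta$, the functions $V_n*\zeta_\delta$ are equicontinuous. Hence $(V_n)$ is precompact in $L^2(B_2)$.
\end{proof}

We use the following known estimate.

\begin{proposition}[\cite{BT,DKP}]\label{lip}
Assume \eqref{sigma}. If $h$ is a weak solution of $Lh=0$ in $B_3$, then
\[
\|h\|_{C^{0,1}(B_1)}^{p-1}\le C\int_{\R^N}|h|^{p-1}(1+|y|)^{-N-sp}\dd y .
\]
\end{proposition}

Indeed, \cite{BT} bounds the Lipschitz norm in terms of $\sup_{B_2}|h|$ and the tail. The supremum is bounded by the $L^p$ mean and the tail in \cite[Theorem 1.1]{DKP}; see also \cite{KKP}. The usual interpolation and absorption replace $L^p$ by $L^{p-1}$, and homogeneity gives the stated form.

\subsection{The excess and its main properties}
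Given $x_0$ and $r$, let $\varrho(y)=\max\{r,|y-x_0|\}$ and $\dd\pi=r^\sigma\varrho^{-N-\sigma}\dd y$. The total mass of $\pi$ does not depend on $x_0$ or $r$. For $u\in L^{p-1}_{sp}$ and $\ell$ affine, define
\[
Q(u,\ell;x_0,r)=\int\big(|u-\ell|/\varrho\big)^{p-1}\dd\pi
\]
and the \emph{excess}
\[
E(u,\ell;x_0,r)=\begin{cases}
\displaystyle\int\psi_{|\nabla\ell|}\big(|u-\ell|/\varrho\big)\dd\pi&\text{if }p\ge2,\\[2mm]
\displaystyle\sup_{t\in\R}\int|J(u-t)-J(\ell-t)|\,\varrho^{1-p}\dd\pi&\text{if }p<2 .
\end{cases}
\]
Note that $S(u;x_0,r)=\inf_cQ(u,c;x_0,r)$.

Both quantities are invariant under rotations. The substitution $u\mapsto(u(x_0+r\,\cdot)-c)/(\lambda r)$, applied also to $\ell$, moves $(x_0,r)$ to $(0,1)$. It multiplies $E$, $Q$ and $r^{\sigma-N}|\mu|(B_{4r}(x_0))$ by the same factor $\lambda^{1-p}$.

\begin{lemma}\label{excess}
Let $\ell,\ell'$ be affine with gradients $A,A'$. Write $E(\ell)$ and $Q(\ell)$ for the above quantities at $(x_0,r)$.

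(a) If $r$ and $x_0$ are replaced by $r'\in[r/M,Mr]$ and $x_0'\in\overline B_{Mr}(x_0)$, then $E(\ell)$ and $Q(\ell)$ change at most by a factor $C_M$.

(b) $\int\psi_{|A|}(|u-\ell|/\varrho)\dd\pi\le CE(\ell)$.

(c) For every $\eps>0$, $E(\ell)\le\eps|A|^{p-1}+C_\eps Q(\ell)$ and $Q(\ell)\le\eps|A|^{p-1}+C_\eps E(\ell)$.

(d) $|J(A)-J(A')|\le C(E(\ell)+E(\ell'))$ and $|\ell(x_0)-\ell'(x_0)|^{p-1}\le Cr^{p-1}(Q(\ell)+Q(\ell'))$.
\end{lemma}
\begin{proof}
Part (a) holds because the two weights $\varrho$ are comparable. For (b) with $p<2$, take $t=\ell(x_0)$, so that $|\ell-t|\le|A|\varrho$, and use \eqref{J}. Part (c) follows from (b), \eqref{young} and the fact that $E\le CQ$ when $p<2$.

On at least half of $B_r(x_0)$ we have $|\ell-\ell'|\ge cr|A-A'|$. So one of $|u-\ell|$ and $|u-\ell'|$ is at least $cr|A-A'|/2$ on a quarter of the ball. By (b), $C(E(\ell)+E(\ell'))$ dominates one of $\psi_{|A|}(|A-A'|)$ and $\psi_{|A'|}(|A-A'|)$. Both are comparable to $|J(A)-J(A')|$. Finally, $|\ell-\ell'|\ge|\ell(x_0)-\ell'(x_0)|$ on half of the ball, which gives the last inequality.
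\end{proof}

\section{Solutions close to an affine function}\label{s3}

In this section $\psi=\psi_1$.

\subsection{A priori estimates}
Let $\ell(x)=x_1$, and let $u=\ell+w$ be a weak solution of \eqref{P} in $B_4$ such that
\begin{equation}\label{hyp}
\int_{\R^N}\psi(|w|)\dd x+|\mu|(B_4)\le d,\qquad 0<d\le1 .
\end{equation}
The function $G=J(Du)-J(D\ell)$ has the sign of $[w]$. By \eqref{J},
\begin{equation}\label{G}
c\,|\omega_1|^{p_1-1}\psi(|Dw|)\le|G|\le C|\omega_1|^{p_0-1}\psi(|Dw|).
\end{equation}
Note that $|\omega_1|^{p_0-1}$ is integrable on the sphere.

\begin{lemma}\label{apriori}
Let $q=1+\sigma/N$. There is $\gamma>0$ such that, for all $k>0$, $0<\delta\le1$ and $K\ge1$,
\begin{gather}
\iint_{B_3\times B_3}|G|\,|[T_kw]|\,|z|^{-N-\sigma}\le Ckd,\label{a1}\\
|B_3\cap\{|w|>k\}|\le C(d/\psi(k))^q,\label{a2}\\
\iint_{(B_3\times B_3)\cap\{|z|<\delta\}}|G|\,|z|^{1-N-\sigma}\le C\delta^\gamma d,\label{a3}\\
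\int_{B_3\cap\{|w|>Kd\}}\psi(|w|)\dd x\le CK^{-\gamma}d.\label{a4}
\end{gather}
\end{lemma}
\begin{proof}
For $3\le b\le\frac72$ set
\begin{gather*}
\Phi(b)=\iint_{B_b\times B_b}|G||z|^{1-N-\sigma},\\
\Theta(b)=\sup_{k>0}\frac1k\iint_{B_b\times B_b}|G||[T_kw]||z|^{-N-\sigma}.
\end{gather*}
Since $u\in W^{s,p}_{loc}(B_4)$, $\Phi$ is finite. Put $M=p_1+\sigma$. For $|z|\ge\delta$ we have $\psi(|Dw|)\le C\delta^{-p_1}(\psi(|w(x)|)+\psi(|w(y)|))$. Hence
\begin{equation}\label{far}
\iint_{\{|z|\ge\delta\}}|G||z|^{-N-\sigma}\le C\delta^{-M}d .
\end{equation}

\emph{Step 1.} Let $3\le b<b+\tau\le\frac72$. Take $\eta\in C_0^\infty(B_{b+\tau/2})$ with $0\le\eta\le1$, $\eta=1$ on $B_b$ and $|\nabla\eta|\le C/\tau$. We use $\eta T_kw$ in \eqref{test} and subtract the equation $L\ell=0$. Since
\[
[\eta T_kw]=\tfrac12(\eta(x)+\eta(y))[T_kw]+\tfrac12(T_kw(x)+T_kw(y))[\eta],
\]
we get $\Theta(b)\le d+\iint|G||[\eta]||z|^{-N-\sigma}$. Splitting at $|z|=\tau/2$ and using \eqref{far}, we obtain
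\begin{equation}\label{step1}
\Theta(b)\le C\tau^{-M}(\Phi(b+\tau)+d).
\end{equation}

\emph{Step 2.} Put $d_*=d+\Theta(b)$. We claim that
\begin{equation}\label{step2}
|B_b\cap\{|w|>k\}|\le C(d_*/\psi(k))^q .
\end{equation}
Define $r$ by $r^N=C_1d_*/\psi(k)$, with $C_1$ large. If $r>1$ there is nothing to prove, so let $r\le1$.

For $x\in B_b$, the points $y\in B_b\cap B_r(x)$ with $|\omega_1|\ge c$ fill a set of measure at least $cr^N$. By \eqref{hyp} and Chebyshev's inequality, at least half of this set satisfies $|w(y)|\le k/2$, if $C_1$ is large enough. If also $|w(x)|>k$, then $|[T_kw]|\ge k/2$ and $|G|\ge c\psi(k)$. Therefore
\[
c\,\psi(k)r^{-\sigma}|B_b\cap\{|w|>k\}|\le\Theta(b),
\]
which gives \eqref{step2}.

\emph{Step 3.} We claim that, for some $\gamma>0$,
\begin{equation}\label{step3}
\iint_{(B_b\times B_b)\cap\{|z|<\delta\}}|G||z|^{1-N-\sigma}\le C\delta^\gamma d_* .
\end{equation}
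By symmetry, it is enough to consider pairs with $|w(y)|\le|w(x)|$. Let $k_j=2^j\psi^{-1}(d_*)$, $X_0=B_b\cap\{|w|\le k_0\}$, and $X_j=B_b\cap\{k_{j-1}<|w|\le k_j\}$ for $j\ge1$. By \eqref{step2},
\[
|X_j|\psi(k_j)\le Cd_*2^{-jp_0\sigma/N}.
\]
Put $M_j=(2^j/\delta)^\gamma$ and let $x\in X_j$. By \eqref{G}, the pairs with $|Dw|\le M_jk_j$ contribute at most $C|X_j|\psi(k_j)M_j^{p_1}\delta^{1-\sigma}$. The other pairs satisfy $|z|\le|[T_{k_j}w]|/(M_jk_j)$, so they contribute at most $\Theta(b)/M_j$. Summing over $j$ gives \eqref{step3}, provided $\gamma p_1<p_0\sigma/N$ and $\gamma(1+p_1)\le1-\sigma$.

\emph{Step 4.} By \eqref{far}, \eqref{step1} and \eqref{step3},
\[
\Phi(b)\le C\delta^\gamma\tau^{-M}(\Phi(b+\tau)+d)+C\delta^{-M}d .
\]
Choose $\delta$ so that the first coefficient equals $\frac12$. Then $\Phi(b)\le\frac12\Phi(b+\tau)+C\tau^{-M'}d$ for some $M'$. The iteration lemma \cite[Lemma 6.1]{Giu} gives $\Phi(13/4)\le Cd$, and so $\Theta(3)\le Cd$. This proves \eqref{a1}, \eqref{a2} and \eqref{a3}. Estimate \eqref{a4} follows by summing \eqref{a2} over $k=2^jKd$, $j\ge0$.
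\end{proof}

In the singular case we need \eqref{a4} with a weight which is large near a hyperplane.

\begin{lemma}\label{trace}
Let $p<2$. There is $\gamma>0$ such that, for every unit vector $e$, every $t\in\R$ and $K\ge1$,
\[
\int_{B_2\cap\{|w|>Kd\}}\psi_{|e\cdot y-t|}(|w(y)|)\dd y\le CK^{-\gamma}d .
\]
\end{lemma}
\begin{proof}
Let $k\le\delta\le1$, $V=T_kw$ and $\Sigma_\delta=\{y\in B_2:|e\cdot y-t|<\delta\}$. We first show that
\begin{equation}\label{slab}
\int_{\Sigma_\delta}V^2\dd y\le C\delta kd .
\end{equation}
By \eqref{hyp}, $\int V^2\le Ckd$. So we may assume $\delta<\frac18$.

If $k\le r\le1$ and $|z|<r$, then $|G|\ge c\psi(|[V]|/r)\ge c|[V]|/r$. Hence \eqref{a1} gives
\[
\iint_{(B_3\times B_3)\cap\{|z|<r\}}[V]^2\le Cr^{N+1+\sigma}kd .
\]
Let $V_r(x)$ be the mean of $V$ over $B_r(x)$. Then $\int_{\Sigma_\delta}|V-V_\delta|^2\le C\delta^{1+\sigma}kd$.

A ball of radius $2r$ meets $\Sigma_\delta$ in a set of measure at most $C\delta r^{N-1}$. Therefore, for $\delta\le r\le\frac14$,
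\[
\int_{\Sigma_\delta}|V_r-V_{2r}|^2\dd x\le Cr^{-2N}\delta r^{N-1}\iint_{(B_3\times B_3)\cap\{|z|<4r\}}[V]^2\le C\delta r^\sigma kd .
\]
For $\frac14<r\le\frac12$ we have $\int_{\Sigma_\delta}V_r^2\le C\delta kd$. Summing the $L^2$ norms over $r=2^i\delta$ proves \eqref{slab}.

Thus $|\Sigma_\delta\cap\{|w|>k\}|\le C\delta d/k$. Interpolating with \eqref{a2}, we get for $\vartheta=(p-1)/2$
\[
|\Sigma_\delta\cap\{|w|>k\}|\le C\delta^{1-\vartheta}(d/k)^{1+\vartheta(q-1)} .
\]

Now let $k\ge d$ and $Y_k=B_2\cap\{k<|w|\le2k\}$. If $k\le1$, the integrand of the lemma is at most $2k\max\{k,|e\cdot y-t|\}^{p-2}$ on $Y_k$. We use the last display for $\delta=2^ik\le1$, and \eqref{a2} where $|e\cdot y-t|\ge\frac12$. Since $p-1-\vartheta>0$, the integral over $Y_k$ is at most $Cd(d/k)^{\vartheta(q-1)}$.

If $k>1$, the integral over $Y_k$ is at most $Ck^{p-1}(dk^{1-p})^q$. This obeys the same bound because $d\le1$. It remains to sum over $k=2^jKd$.
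\end{proof}

\subsection{The linearized problem}
The linearization of $L$ at $x_1$ is a multiple of
\[
L_0\phi(x)=\mathrm{P.V.}\int(\phi(x)-\phi(y))K_0(x-y)\dd y,\qquad K_0(z)=|z_1|^{p-2}|z|^{-N-sp}.
\]
This is a symmetric stable operator of order $1+\sigma\in(1,2)$. Its spectral measure $|\omega_1|^{p-2}\dd\omega$ is finite and nondegenerate. By Ros-Oton and Serra \cite[Theorem 1.1]{RS}, for $f\in C_0^\infty(\R^N)$,
\begin{equation}\label{RS}
\|f\|_{C^{1,\sigma}(B_{1/2})}\le C\big(\|f\|_{L^\infty(\R^N)}+\|L_0f\|_{L^\infty(B_1)}\big).
\end{equation}

\begin{lemma}\label{linear}
Let $\|v\|_{L^1(\R^N)}\le1$ and $|L_0v|\le1$ in $B_1$ in the sense of distributions. If $p<2$, assume also that $\sup_t\int|v||y_1-t|^{p-2}\dd y\le1$. Then $\|v\|_{C^{1,\sigma}(B_{1/2})}\le C$.
\end{lemma}
\begin{proof}
The assumptions survive mollification, with $B=B_{9/10}$ in place of $B_1$. So we may suppose that $v$ is smooth.

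Let $B_r(x_0)\subset B$, and let $\eta\in C_0^\infty(B_r(x_0))$ be a cutoff equal to $1$ on $B_{r/2}(x_0)$. The integral assumptions give $|L_0((1-\eta)v)|\le Cr^{-N-1-\sigma}$ in $B_{r/4}(x_0)$. Applying a rescaling of \eqref{RS} to $\eta v$, we obtain
\begin{equation}\label{RSloc}
r\sup_{B_{r/8}(x_0)}|\nabla v|+r^{1+\sigma}|\nabla v|_{C^\sigma(B_{r/8}(x_0))}\le C\Big(\sup_{B_r(x_0)}|v|+r^{-N}\Big).
\end{equation}

Let $x_0$ maximize $\dist(x,\partial B)^N|v(x)|$ in $B$. Put $2r=\dist(x_0,\partial B)$ and $H=|v(x_0)|$, so that $|v|\le2^NH$ in $B_r(x_0)$. If $H\ge r^{-N}$, then \eqref{RSloc} gives $|v|\ge H/2$ on $B_{cr}(x_0)$, and so $Hr^N\le C\|v\|_{L^1}$. In either case $Hr^N\le C$. Hence $|v|\le C$ in $B_{3/4}$, and \eqref{RSloc} completes the proof.
\end{proof}

\begin{lemma}\label{positive}
Let $V\in L^\infty(\R^N)$ be nonnegative and not a.e.\ zero. If $L_0V\ge0$ in $\R^N$ in the sense of distributions, then $\operatorname{ess\,inf}_{B_1}V>0$.
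\end{lemma}
\begin{proof}
The function $\bar K=\min\{K_0,1\}$ is integrable and a.e.\ positive. So $V*\bar K$ is continuous and positive. Hence the mollifications $V_\eps$ satisfy $V_\eps*\bar K\ge c_1>0$ on $B_2$, uniformly in small $\eps$.

Take $\eta\in C_0^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. If $V_\eps-c\eta$ takes a negative value, it has a negative global minimum at some $x_0\in B_2$. Then
\begin{align*}
0\le L_0V_\eps(x_0)&\le c\|L_0\eta\|_{L^\infty}-\int(V_\eps(y)-c)\bar K(x_0-y)\dd y\\
&\le c\big(\|L_0\eta\|_{L^\infty}+\|\bar K\|_{L^1}\big)-c_1 .
\end{align*}
This is impossible for a small $c>0$ independent of $\eps$. So $V\ge c$ a.e.\ in $B_1$.
\end{proof}

\subsection{Decay of the excess}

\begin{proposition}\label{flat}
There are $\theta_1\in(0,\frac14)$ and $\eps_1>0$ with the following property. Let $u$ be a weak solution of \eqref{P} in $B_4$, let $|\nabla\ell|=1$, and put $E=E(u,\ell;0,1)$. If $E\le\eps_1$ and $|\mu|(B_4)\le\eps_1E$, then there is an affine $\ell'$ with $E(u,\ell';0,\theta_1)\le E/2$.
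\end{proposition}
\begin{proof}
We may take $\ell=x_1$ and $E>0$. Fix $\theta\in(0,\frac14)$. Consider solutions $u_n$ with excesses $0<E_n\to0$ and $|\mu_n|(B_4)=o(E_n)$. It suffices to find, along a subsequence, affine functions $\ell_n$ such that
\begin{equation}\label{goal}
\limsup_nE(u_n,\ell_n;0,\theta)/E_n\le C\theta^\sigma\log(1/\theta),
\end{equation}
with $C=C(N,s,p)$. Indeed, we then choose $\theta_1$ so that the right-hand side is less than $\frac12$, and obtain $\eps_1$ by contradiction.

\emph{Step 1: removing the tail.} For $b\in\{2,5\}$, the function $\ell+(u_n-\ell)\chi_{B_b}$ is a weak solution in $B_{b-1}$ with datum $\mu_n+f_n^b$, where
\[
f_n^b(x)=2\int_{|y|>b}\frac{J(u_n(x)-\ell(y))-J(u_n(x)-u_n(y))}{|x-y|^{N+sp}}\dd y .
\]
If $p<2$, the definition of the excess with $t=u_n(x)$ gives $|f_n^b|\le CE_n$. If $p\ge2$, then \eqref{J} gives $|f^b_n|\le CE_n(1+|u_n-\ell|)^{p-2}$, and $u_n\to\ell$ in $L^{p-1}(B_4)$. In both cases
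\begin{equation}\label{fn}
\big\|(|f^b_n|/E_n-C)_+\big\|_{L^1(B_{b-1})}\to0 .
\end{equation}
Hence, for large $n$, the function $w_n=(u_n-\ell)\chi_{B_5}$ satisfies \eqref{hyp} with $d=d_n:=CE_n$. Let $G_n$ be the corresponding function $G$.

\emph{Step 2: compactness.} Put $v_n=w_n/d_n$. On $(B_3\times B_3)\cap\{|\omega_1|\ge\frac12\}$ we have $|G_n|\ge c_Kd_n|[T_Kv_n]|$. By \eqref{a1} with $k=Kd_n$, Lemma \ref{rellich} applies to $T_Kv_n$ for every $K$. Along a diagonal subsequence, $v_n$ converges a.e.\ in $B_2$ to some $v$, which we extend by zero.

Fatou's lemma gives $\|v\|_{L^1}\le C$. If $p<2$, applied to the definition of $E_n$ it also gives $\sup_t\int|v||y_1-t|^{p-2}\dd y\le C$. By \eqref{a4} and Vitali's theorem,
\begin{equation}\label{L1}
\psi(|w_n|)/d_n\to|v|\quad\text{in }L^1(B_2).
\end{equation}

\emph{Step 3: the limit equation.} Let $\hat G_n$ correspond to $w_n\chi_{B_2}$, and let $\phi\in C_0^\infty(B_1)$. By Step 1 with $b=2$,
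\[
\limsup_n\frac1{d_n}\Big|\iint\hat G_n[\phi]|z|^{-N-\sigma}\Big|\le C\|\phi\|_{L^1}.
\]
By \eqref{a3}, the region $|z|<\delta$ contributes at most $C\delta^\gamma\|\nabla\phi\|_{L^\infty}$. On $|z|\ge\delta$ we have $\hat G_n/d_n\to(p-1)|\omega_1|^{p-2}Dv$ a.e. There \eqref{G} and \eqref{L1} provide majorants that converge in $L^1$, so we may pass to the limit.

Letting $n\to\infty$ and then $\delta\to0$, we get $|\int vL_0\phi|\le C\|\phi\|_{L^1}$. By Lemma \ref{linear}, $\|v\|_{C^{1,\sigma}(B_{1/2})}\le C$. Let $\ell_v$ be the first order Taylor polynomial of $v$ at $0$, and set $\ell_n=\ell+d_n\ell_v$.

\emph{Step 4: proof of \eqref{goal}.} Let $\varrho=\max\{\theta,|y|\}$. We have
\begin{gather*}
|\ell_n-\ell|\le Cd_n|y|\quad\text{outside }B_{1/2},\\
|u_n-\ell_n|\le Cd_n\varrho^{1+\sigma}+d_n|v_n-v|\quad\text{in }B_{1/2}.
\end{gather*}

Suppose $p\ge2$. The complement of $B_{1/2}$ contributes at most $C\theta^\sigma d_n$ to the excess. The ball $B_{1/2}$ contributes at most
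\[
Cd_n\theta^\sigma\int_{B_{1/2}}\varrho^{-N}\dd y+C_\theta\int_{B_{1/2}}\psi(d_n|v_n-v|)\dd y .
\]
The last integral is $o(d_n)$ by \eqref{a4}. This proves \eqref{goal}.

Suppose $p<2$. Fix $t$ and put $a=|\ell_n-t|$. The integrals of $a^{p-2}$ and of $|\ell-t|^{p-2}$ over $B_r$ are at most $Cr^{N+p-2}$. Outside $B_{1/2}$ we add and subtract $J(\ell-t)$. The contribution of this region is then at most
\[
C\theta^\sigma\Big(E_n+d_n\int_{|y|>1/2}|\ell-t|^{p-2}|y|^{1-N-sp}\dd y\Big)\le C\theta^\sigma d_n .
\]
The ball $B_{1/2}$ contributes at most
\[
Cd_n\theta^\sigma\int_{B_{1/2}}a^{p-2}\varrho^{1+\sigma-N-sp}\dd y+C_\theta\int_{B_{1/2}}\psi_a(d_n|v_n-v|)\dd y .
\]
The first integral is at most $C\log(1/\theta)$, since each dyadic annulus gives $O(1)$.

For the second, let $K\ge1+\sup_{B_{1/2}}|v|$. On $\{|v_n|>K\}$ we have $d_n|v_n-v|\le2|w_n|$, so Lemma \ref{trace} bounds this part by $CK^{-\gamma}d_n$. The remaining part is at most
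\[
d_n\int_{B_{1/2}}a^{p-2}\min\{|v_n-v|,2K\}\dd y .
\]
This is $o(d_n)$ uniformly in $t$, because $a^{p-2}$ is bounded in $L^\kappa(B_{1/2})$ for some $\kappa>1$. Letting $n\to\infty$ and then $K\to\infty$ proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{flatreg}
There are $\eps_2,\beta>0$ with the following property. Let $u$ be a Lipschitz weak solution of $Lu=0$ in $\R^N$, and suppose that $Q(u,\ell;0,1)\le\eps_2$ for some affine $\ell$ with $|\nabla\ell|=1$. Then $u\in C^{1,\beta}(B_1)$ and $|\nabla u|_{C^\beta(B_1)}\le C$.
\end{corollary}
\begin{proof}
By Lemma \ref{excess}(a),(c), $E(u,\ell;x,1)\le\eps$ for all $x\in B_1$, where $\eps$ is as small as we wish if $\eps_2$ is small. Iterating Proposition \ref{flat} produces affine functions $\ell_j$, with gradients $A_j(x)$, such that $E(u,\ell_j;x,\theta_1^j)\le2^{-j}\eps$. The iteration does not stop: Lemma \ref{excess}(a),(d) gives $|J(A_{j+1}(x))-J(A_j(x))|\le C2^{-j}\eps$, and so $\frac12\le|A_j(x)|\le2$.

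Thus $|A_j(x)-A(x)|\le C2^{-j}$ for some vector $A(x)$. The same lemma gives $|A_j(x)-A_j(y)|\le C2^{-j}$ when $|x-y|\le\theta_1^j$. So $A$ is H\"older continuous. At a point of differentiability, the excess with respect to the tangent plane tends to $0$. Hence $A=\nabla u$ a.e., by Lemma \ref{excess}(d).
\end{proof}

\section{Entire solutions}\label{s4}

\subsection{A strong maximum principle for the gradient}

\begin{proposition}\label{smp}
Let $u$ be a Lipschitz weak solution of $Lu=0$ in $\R^N$ with $|\nabla u|\le1$ a.e. If $u$ is $C^{1,\beta}$ near the origin and $|\nabla u(0)|=1$, then $u$ is affine.
\end{proposition}
\begin{proof}
After a rotation and a dilation, $\nabla u(0)=e_1$, $u\in C^{1,\beta}(B_2)$, and $\partial_1u\ge\frac12$ in $B_2$. Put $v=1-\partial_1u\ge0$. If $v=0$ a.e., then $\nabla u=e_1$ a.e.\ and we are done. Suppose that this is not the case.

\emph{Step 1: the equation for difference quotients.} For $0<h<1$ let
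\[
u^h=u(\cdot+he_1),\qquad v_h=1-(u^h-u)/h .
\]
Then $v_h$ is Lipschitz and $0\le v_h\le2$. As $h\to0$, $v_h\to v$ a.e.\ in $\R^N$ and uniformly in $B_1$. Subtracting the equations of $u$ and $u^h$, we get
\begin{equation}\label{lin}
\iint a_h[v_h][\phi]\,|z|^{-N-1-\sigma}=0
\end{equation}
for Lipschitz $\phi$ with compact support in $B_1$. Here
\[
a_h=(p-1)\int_0^1|(1-\tau)Du+\tau Du^h|^{p-2}\dd\tau\le C|Du|^{p_0-1}.
\]

Let $\nu_R$ be the finite measure with density $\min\{1,|z|^2\}|z|^{-N-1-\sigma}$ on the set of pairs with $x\in B_R$ or $y\in B_R$. We claim that
\begin{equation}\label{weight}
\partial_1u\ge\tfrac12\ \text{ in }B_R\quad\Longrightarrow\quad\iint|Du|^{-b}\dd\nu_R\le C_{R,b}\quad\text{for }0\le b<1 .
\end{equation}
Integration along lines parallel to $e_1$ gives $\int_U|u-t|^{-b}\le C_b(\operatorname{diam}U)^{N-b}$ for every convex $U\subset B_R$ and every $t$. So the integral of $|Du|^{-b}$ over $\{x\in B_R,\ \rho\le|z|<2\rho\}$ is at most $C_{R,b}\,\rho^N\max\{1,\rho\}^b$. Summing over dyadic $\rho$ proves \eqref{weight}.

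Since $1-p_0<1$, it follows that $a_h$ is bounded in $L^\kappa(\nu_1)$ for some $\kappa>1$.

Let $k>0$, $W=v_h+k$ and $\eta\in C_0^\infty(B_1)$. Taking $\phi=\eta^2/W$ in \eqref{lin} gives the Picone identity
\begin{equation}\label{picone}
\iint a_hW(x)W(y)[\eta/W]^2|z|^{-N-1-\sigma}=\iint a_h[\eta]^2|z|^{-N-1-\sigma}.
\end{equation}
Next let $F(t)=t/(t+k)$ and $0\le\phi\in C_0^\infty(B_1)$. Since $F$ is concave, $[v_h][\phi F'(v_h)]\le[F(v_h)][\phi]$. Hence
\begin{equation}\label{super}
\iint a_h[F(v_h)][\phi]\,|z|^{-N-1-\sigma}\ge0 .
\end{equation}

\emph{Step 2: $v>0$ a.e.\ in $B_{1/2}$.} Take $\eta=1$ on $B_{1/2}$ in \eqref{picone}. The right-hand side is bounded uniformly in $h$ and $k$. Let $h\to0$ and then $k\to0$. The integrand on the left tends to $+\infty$ at a.e.\ pair such that $x\in B_{1/2}$, $v(x)=0$, $v(y)>0$ and $u(x)\ne u(y)$. The last condition holds a.e., because $\partial_1u>0$ in $B_1$. The set $\{v>0\}$ has positive measure, so Fatou's lemma proves the claim.

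\emph{Step 3: blow-up.} For $r\le\frac12$ let $m(r)$ be the largest median of $v$ on $B_r$. By Step 2 and $v(0)=0$, we have $0<m(r)\le C_ur^\beta$. Choose $r_n\le1/n$ at which $m(r)r^{-\beta/2}$ is at least half of its supremum on $(0,1/n]$. With $k_n=m(r_n)$, this gives
\begin{equation}\label{median}
m(\rho r_n)\le2\rho^{\beta/2}k_n\quad\text{for }0<\rho\le1 .
\end{equation}
Choose $h_n\to0$ with $\sup_{B_1}|v_{h_n}-v|\le k_n/n$, and set
\[
V_n(x)=\frac{v_{h_n}(r_nx)}{v_{h_n}(r_nx)+k_n}\in[0,1],\qquad a^n(x,y)=a_{h_n}(r_nx,r_ny).
\]

Fix $R$. Since $\nabla u$ is continuous at $0$, we have $a^n\to(p-1)|\omega_1|^{p-2}$ a.e. For large $n$ we also have $a^n\ge c$ on $(B_R\times B_R)\cap\{|\omega_1|\ge\frac12\}$. Applying \eqref{weight} to $u(r_n\,\cdot)/r_n$ shows that $a^n$ is bounded in $L^\kappa(\nu_R)$. So $a^n$ converges in $L^1(\nu_R)$.

Since $W(x)W(y)[1/W]^2\ge[k/W]^2$, the rescaled identity \eqref{picone} yields
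\[
\iint_{B_R\times B_R}a^n[V_n]^2|z|^{-N-1-\sigma}\le C_R .
\]
By Lemma \ref{rellich}, applied on arbitrarily large balls, a subsequence of $V_n$ converges a.e.\ in $\R^N$ to some $V$.

We now pass to the limit in the rescaled inequality \eqref{super}. By the Cauchy--Schwarz inequality, the last display and the uniform integrability of $a^n$, the region $|z|<\delta$ contributes $o(1)$ as $\delta\to0$, uniformly in $n$. On $|z|\ge\delta$ we use $|[V_n]|\le1$ and the convergence of $a^n$. Hence $L_0V\ge0$ in $\R^N$.

By the choice of $k_n$, $V\ge\frac12$ on at least half of $B_1$. By \eqref{median}, $V\le2\rho^{\beta/2}$ on at least half of $B_\rho$, for every $\rho\le1$. This contradicts Lemma \ref{positive}.
\end{proof}

\subsection{The Liouville property: Proof of Theorem \ref{liou}}
Let $\mathcal F$ be the set of $1$-Lipschitz weak solutions of $Lu=0$ in $\R^N$ with $u(0)=0$. It is invariant under $u\mapsto u(r\,\cdot)/r$. It is compact for locally uniform convergence, because $[\phi]|z|^{-N-\sigma}$ is integrable for $\phi\in C_0^\infty$. The function
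\[
f(u,r)=\min_{|e|=1}Q(u,e\cdot x;0,r)
\]
is continuous on $\mathcal F\times(0,\infty)$.

We claim that there is $\delta>0$ such that
\begin{equation}\label{claim}
u\in\mathcal F\text{ differentiable at }0,\ \ |\nabla u(0)|\ge1-\delta\quad\Longrightarrow\quad f(u,r)\ne\eps_2\ \text{ for all }r>0 .
\end{equation}
Otherwise, after rescaling, there are $u_n\in\mathcal F$ with $f(u_n,1)=\eps_2$ and $|\nabla u_n(0)|\to1$. By Corollary \ref{flatreg} they are bounded in $C^{1,\beta}(B_1)$. A limit $u\in\mathcal F$ is then $C^{1,\beta}$ near $0$, with $|\nabla u(0)|=1$ and $f(u,1)=\eps_2$. But Proposition \ref{smp} gives $f(u,1)=0$. This proves \eqref{claim}.

Now let $u$ be a nonconstant entire solution with linear growth. Proposition \ref{lip}, applied to $u(R\,\cdot)/R$ with $R\to\infty$, shows that $u$ is globally Lipschitz. Normalize it so that $\|\nabla u\|_{L^\infty}=1$. After a translation and the subtraction of a constant, $u\in\mathcal F$, $u$ is differentiable at $0$, and $|\nabla u(0)|\ge1-\delta$.

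Then $\limsup_{r\to0}f(u,r)\le C\delta^{p-1}$, which is less than $\eps_2$ if $\delta$ is small. By \eqref{claim} and continuity, $f(u,r)<\eps_2$ for all $r$. Corollary \ref{flatreg} gives $|\nabla u|_{C^\beta(B_r)}\le Cr^{-\beta}$ for all $r$, so $u$ is affine.\qed

\section{Equations with measure data}\label{s5}

\subsection{Decay at every scale}
We begin with the degenerate regime.

\begin{lemma}\label{degenerate}
There is $C_0$ such that, for every $\eps>0$, there are $\theta\in(0,\frac14)$ and $\delta>0$ with the following property. If $u$ is a weak solution of \eqref{P} in $B_4$ with $Q(u,0;0,1)\le1$ and $|\mu|(B_4)\le\delta$, then $Q(u,\ell;0,\theta)\le\eps$ for some affine $\ell$ with $|\nabla\ell|\le C_0$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We first consider weak solutions of $Lh=0$ in $B_3$ with $Q(h,0;0,1)\le2$. By Proposition \ref{lip}, $\|h\|_{C^{0,1}(B_1)}\le C_0$. We claim that
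\[
\min_{|\nabla\ell|\le C_0}Q(h,\ell;0,\theta)\to0\quad\text{as }\theta\to0,\text{ uniformly in }h .
\]
Take any such $h_n$ and any $\rho_n\to0$. The functions $H_n=(h_n(\rho_n\,\cdot)-h_n(0))/\rho_n$ are $C_0$-Lipschitz in $B_{1/\rho_n}$, and
\[
\int_{|y|>1/\rho_n}|H_n|^{p-1}|y|^{-N-sp}\dd y\le C\rho_n^\sigma .
\]
So a subsequence converges, locally uniformly and in $L^{p-1}_{sp}$, to a $C_0$-Lipschitz entire solution $H$. By Theorem \ref{liou}, $H$ is affine. Since $Q(H_n,H;0,1)\to0$, the claim follows.

\emph{Step 2.} Let $h$ be the weak solution of $Lh=0$ in $B_3$ with $h=u$ outside $B_3$; see \cite[Proposition 2.12]{BLS}. Testing both equations with $T_k(u-h)/k$, we get
\[
\frac1k\iint\big(J([u])-J([h])\big)[T_k(u-h)]\,|z|^{-N-sp}\le\delta .
\]
The integrand is nonnegative. For large $C_1$, the set $Y=\{y\in B_4\setminus B_3:|u(y)|\le C_1\}$ has measure at least $c$. Keeping only $x\in B_3$ and $y\in Y$, and letting $k\to0$, we obtain
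\[
\int_{B_3}\int_Y|J(u(x)-u(y))-J(h(x)-u(y))|\dd y\dd x\le C\delta .
\]
By \eqref{J}, it follows that $\int_{B_3}\psi_{a(x)}(|u-h|)\dd x\le C\delta$, where $a=0$ if $p\ge2$ and $a=C_1+|u|$ if $p<2$. By \eqref{young}, $\int|u-h|^{p-1}\to0$ as $\delta\to0$, uniformly in $u$.

In particular $Q(h,0;0,1)\le2$ for small $\delta$. Since
\[
Q(u,\ell;0,\theta)\le CQ(h,\ell;0,\theta)+C_\theta\int|u-h|^{p-1},
\]
it suffices to choose $\theta$ by Step 1 and then $\delta$.
\end{proof}

\begin{proposition}\label{decay}
There are $\theta_1,\theta_2\in(0,\frac14)$ with the following property. Let $u$ be a SOLA of \eqref{P}, let $\overline B_{4r}(x_0)\subset\Omega$, and let $\ell$ be affine. Then there are $\theta\in\{\theta_1,\theta_2\}$ and an affine $\ell'$ such that
\begin{equation}\label{dec}
E(u,\ell';x_0,\theta r)\le\tfrac12E(u,\ell;x_0,r)+Cr^{\sigma-N}|\mu|(\overline B_{4r}(x_0)).
\end{equation}
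\end{proposition}
\begin{proof}
Take $x_0=0$ and $r=1$, and write $E=E(u,\ell;0,1)$ and $A=\nabla\ell$. Suppose first that $u$ is a weak solution. Let $\delta_0\le\eps_1$ be a small constant, fixed below.

If $E=0$ or $|\mu|(B_4)>\delta_0E$, then \eqref{dec} holds with $\ell'=\ell$ and $\theta=\theta_1$, by Lemma \ref{excess}(a). So let $E>0$ and $|\mu|(B_4)\le\delta_0E$.

If $E\le\eps_1|A|^{p-1}$, we apply Proposition \ref{flat} to $u/|A|$.

If $E>\eps_1|A|^{p-1}$, Lemma \ref{excess}(c) gives $Q(u,\ell(0);0,1)\le C_2E$. We apply Lemma \ref{degenerate} to $(u-\ell(0))/(C_2E)^{1/(p-1)}$. Given $\eps$, and for small $\delta_0$, this yields $\theta_2$ and $\ell'$ with
\[
|\nabla\ell'|^{p-1}\le CE,\qquad Q(u,\ell';0,\theta_2)\le C\eps E .
\]
By Lemma \ref{excess}(c), $E(u,\ell';0,\theta_2)\le C(\eps'+C_{\eps'}\eps)E$ for every $\eps'>0$. We choose first $\eps'$, then $\eps$, and then $\delta_0$, so that this is at most $E/2$.

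Now let $u$ be a SOLA, with approximating weak solutions $u_n$. Then $E(u_n,\ell;0,1)\to E$. For $p\ge2$ this follows by dominated convergence. For $p<2$ it follows from $|J(\xi)-J(\zeta)|\le2|\xi-\zeta|^{p-1}$.

By Lemma \ref{excess}(c),(d), the affine functions $\ell_n'$ obtained for $u_n$ have bounded coefficients. Along a subsequence they converge, $\theta$ is constant, and $u_n\to u$ a.e. Fatou's lemma and Definition \ref{def} give \eqref{dec}.
\end{proof}

\subsection{Potential estimates: Proof of Theorems \ref{main} and \ref{osc}}
Let $B_R(x)\subset\Omega$. Put $r_0=R/8$, and let $\ell_0$ be a constant realizing $S(u;x,R)$. Proposition \ref{decay} gives radii $r_j$, with $r_{j+1}/r_j\in\{\theta_1,\theta_2\}$, and affine functions $\ell_j$, with gradients $A_j$, such that
\begin{equation}\label{rec}
E_{j+1}\le\tfrac12E_j+Cm_j .
\end{equation}
Here $E_j=E(u,\ell_j;x,r_j)$ and $m_j=r_j^{\sigma-N}|\mu|(\overline B_{4r_j}(x))$.

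Fix $\alpha_0\in(0,\sigma)$ with $\min\{\theta_1,\theta_2\}^{\alpha_0}\ge\frac34$. For $0\le\alpha\le\alpha_0$ put
\[
\Lambda_\alpha(x)=R^{-\alpha}S(u;x,R)+I^R_{\sigma-\alpha}[\mu](x).
\]
The intervals $(4r_j,8r_j)$ are disjoint, so $\sum_jr_j^{-\alpha}m_j\le CI^R_{\sigma-\alpha}[\mu](x)$. By \eqref{rec},
\[
r_{j+1}^{-\alpha}E_{j+1}\le\tfrac23r_j^{-\alpha}E_j+Cr_j^{-\alpha}m_j .
\]
Since $E_0\le CS(u;x,R)$, summation gives
\begin{equation}\label{sum}
\sum_{j\ge0}r_j^{-\alpha}E_j\le C\Lambda_\alpha(x).
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
By Lemma \ref{excess}(a),(d), $|J(A_{j+1})-J(A_j)|\le C(E_j+E_{j+1})$. By \eqref{sum} with $\alpha=0$, the vectors $A_j$ converge to some $A$, and
\begin{equation}\label{tail}
|J(A_j)-J(A)|\le C\sum_{i\ge j}E_i .
\end{equation}
As $A_0=0$, we obtain $|A|^{p-1}+\sup_j|A_j|^{p-1}\le C\Lambda_0(x)$.

By Lemma \ref{excess}(c), the numbers $Q_j=Q(u,\ell_j;x,r_j)$ are at most $C\Lambda_0(x)$ and tend to $0$. By Lemma \ref{excess}(d), $\ell_j(x)$ converges to a number $u^*(x)$, with
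\[
|\ell_j(x)-u^*(x)|\le Cr_j\sup_{i\ge j}Q_i^{1/(p-1)} .
\]
Hence the affine function $\ell^*(y)=u^*(x)+A\cdot(y-x)$ satisfies $Q(u,\ell^*;x,r)\to0$ as $r\to0$. So $\nabla u(x)=A$, and \eqref{mainest} is proved.

The same bounds give $Q(u,u^*(x);x,r)\le C\Lambda_0(x)$ for all $r\le R$. Moreover, $u^*=u$ a.e.\ by the Lebesgue differentiation theorem. Using Lemma \ref{excess}(a),(d) with $r=|x-y|$, we find
\begin{equation}\label{haj}
|u^*(x)-u^*(y)|\le C|x-y|\big(\Lambda_0(x)+\Lambda_0(y)\big)^{\frac1{p-1}}
\end{equation}
whenever $|x-y|\le R$ and $B_R(x)\cup B_R(y)\subset\Omega$.

If $I^1_\sigma[\mu]^{1/(p-1)}\in L^q_{loc}$, then \eqref{haj} and Haj\l asz's criterion \cite{H} give $u\in W^{1,q}_{loc}$. The weak gradient coincides a.e.\ with the approximate gradient, and hence with $\nabla u$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{osc}}]
Let $0<|x-y|\le R/8$. Perform the above construction at $x$ and at $y$, using primes for the objects at $y$. Let $j$ and $j'$ be the first indices with $r_j\le|x-y|$ and $r'_{j'}\le|x-y|$. Both radii are comparable to $|x-y|$. By Lemma \ref{excess}(a),(d), $|J(A_j)-J(A'_{j'})|\le C(E_j+E'_{j'})$. So \eqref{tail} gives
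\begin{equation}\label{two}
|J(\nabla u(x))-J(\nabla u(y))|\le C\sum_{i\ge j}E_i+C\sum_{i\ge j'}E_i' .
\end{equation}
Estimate \eqref{oscest} follows from \eqref{sum} and $S(u;y,R)\approx S(u;x,R)$.

Under the assumption of (i), $\Lambda_0$ is locally bounded. So $u^*$ is locally Lipschitz, by \eqref{haj}. By \eqref{rec},
\[
\sum_{i\ge j}E_i\le2^{1-j}E_0+C\sum_{i<j}2^{i-j}m_i+CI^{8r_j}_\sigma[\mu](x),\qquad m_i\le CI_\sigma^{4^{-i}R}[\mu](x).
\]
The right-hand side of the first inequality tends to $0$ locally uniformly as $j\to\infty$. By \eqref{two}, $\nabla u$ is continuous.

For $\mu\in L^{N/\sigma,1}$, the assumption of (i) follows from
\[
I^r_\sigma[\mu]\le C\int_0^{|B_r|}t^{\sigma/N-1}\mu^{**}(t)\dd t,
\]
where $\mu^{**}$ is the averaged decreasing rearrangement.

In case (ii), $I^R_{\sigma-\alpha}[\mu]$ is locally bounded for $\alpha<\sigma-N/q$. So \eqref{oscest} shows that $J(\nabla u)$, and hence $\nabla u$, is locally H\"older continuous.
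\end{proof}

\subsection{Absorption nonlinearities: Proof of Corollary \ref{dir}}
The solution in \cite{G} is obtained by truncating $g$ and mollifying $\mu$. The approximations vanish outside $\Omega$ and converge in $L^q$ for some $q>p-1$. Their nonlinear terms converge in $L^1(\Omega)$. A diagonal sequence thus consists of weak solutions whose data differ from mollifications of $\mu-g(u)$ by terms tending to $0$ in $L^1(\Omega)$. Hence $u$ is a SOLA with datum $\mu-g(u)\in\mathfrak M_b(\Omega)$.

By \cite[Theorem 1.2]{G}, the norm of $|u|^{p-1}$ in $L_w^{N/(N-sp)}(\R^N)$ is at most $C|\mu|(\Omega)$. Therefore $\int_{B_r(x)}|u|^{p-1}\le Cr^{sp}|\mu|(\Omega)$ for all $r$. Summing over dyadic annuli gives $S(u;x,R)\le CR^{\sigma-N}|\mu|(\Omega)$. The conclusion follows from Theorem \ref{main} and the weak type estimate for the Riesz potential of a finite measure.\qed

\begin{thebibliography}{99}

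\bibitem{BT} A. Biswas, E. Topp, \emph{Lipschitz regularity of fractional $p$-Laplacian}, Ann. PDE 11 (2025).

\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Nonlinear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{BLS} L. Brasco, E. Lindgren, A. Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. 338 (2018), 782--846.

\bibitem{BCDKS} D. Breit, A. Cianchi, L. Diening, P. Kaplick\'y, S. Schwarzacher, \emph{Pointwise Calder\'on--Zygmund gradient estimates for the $p$-Laplace system}, J. Math. Pures Appl. 114 (2018), 146--190.

\bibitem{DKP} A. Di Castro, T. Kuusi, G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1279--1299.

\bibitem{DKLN} L. Diening, K. Kim, H.-S. Lee, S. Nowak, \emph{Nonlinear nonlocal potential theory at the gradient level}, J. Eur. Math. Soc. (2025).

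\bibitem{DZ} H. Dong, H. Zhu, \emph{Gradient estimates for singular $p$-Laplace type equations with measure data}, J. Eur. Math. Soc. 26 (2024).

\bibitem{DM1} F. Duzaar, G. Mingione, \emph{Gradient estimates via non-linear potentials}, Amer. J. Math. 133 (2011), 1093--1149.

\bibitem{DM2} F. Duzaar, G. Mingione, \emph{Gradient estimates via linear and nonlinear potentials}, J. Funct. Anal. 259 (2010), 2961--2998.

\bibitem{GJS} D. Giovagnoli, D. Jesus, L. Silvestre, \emph{$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions}, preprint (2025).

\bibitem{Giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{G} K. T. Gkikas, \emph{Nonlinear nonlocal equations involving subcritical or power nonlinearities and measure data}, arXiv preprint (2023).

\bibitem{H} P. Haj\l asz, \emph{A new characterization of the Sobolev space}, Studia Math. 159 (2003), 263--275.

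\bibitem{KiM} T. Kilpel\"ainen, J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.

\bibitem{KLL} M. Kim, K.-A. Lee, S.-C. Lee, \emph{The Wiener criterion for nonlocal Dirichlet problems}, Comm. Math. Phys. 400 (2023), 1961--2003.

\bibitem{KKP} J. Korvenp\"a\"a, T. Kuusi, G. Palatucci, \emph{Fractional superharmonic functions and the Perron method for nonlinear integro-differential equations}, Math. Ann. 369 (2017), 1443--1489.

\bibitem{KM1} T. Kuusi, G. Mingione, \emph{Linear potentials in nonlinear potential theory}, Arch. Ration. Mech. Anal. 207 (2013), 215--246.

\bibitem{KM2} T. Kuusi, G. Mingione, \emph{A nonlinear Stein theorem}, Calc. Var. Partial Differential Equations 51 (2014), 45--86.

\bibitem{KM3} T. Kuusi, G. Mingione, \emph{Guide to nonlinear potential estimates}, Bull. Math. Sci. 4 (2014), 1--82.

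\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire, \emph{Nonlocal equations with measure data}, Comm. Math. Phys. 337 (2015), 1317--1368.

\bibitem{KNS} T. Kuusi, S. Nowak, Y. Sire, \emph{Gradient regularity and first-order potential estimates for a class of nonlocal equations}, preprint (2022).

\bibitem{LZ} Y. Li, C. Zhang, \emph{Gradient estimates for the fractional $p$-Laplacian in the superquadratic regime}, arXiv:2609.06924.

\bibitem{M} G. Mingione, \emph{Gradient potential estimates}, J. Eur. Math. Soc. 13 (2011), 459--486.

\bibitem{NP} Q.-H. Nguyen, N. C. Phuc, \emph{A comparison estimate for singular $p$-Laplace equations and its consequences}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{RS} X. Ros-Oton, J. Serra, \emph{Regularity theory for general stable operators}, J. Differential Equations 260 (2016), 8675--8715.

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

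\end{thebibliography}
\end{document}
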